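# Cohen's idempotent theorem for central measures, and amenability of centres of group algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every central idempotent measure on a locally compact group is a signed sum of character idempotents of compact subgroups with finitely many conjugates. The complexity of the sum is bounded in terms of the norm of the measure alone. We deduce the conjecture of Azimifard, Samei and Spronk that, for compact $G$, the centre of $L^1(G)$ is amenable if and only if $G$ has an open abelian subgroup. We also determine all discrete groups for which the centre of $\ell^1(G)$ is amenable, answering a question of Alaghmandan, Choi and Samei. A lemma used for this also proves the conjecture of Alaghmandan and Spronk on central Fourier algebras.

## 1. Introduction

Let $G$ be a locally compact group and $\mathrm M(G)$ its measure algebra. A measure $\mu$ is *central* if it is invariant under conjugation. In that case $\pi(\mu)=\int\pi\,d\mu$ is a scalar $\hat\mu(\pi)$ for each irreducible unitary representation $\pi$.

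A *pair* $(H,\sigma)$ consists of a compact subgroup $H\le G$ and a class $\sigma\in\widehat H$, with degree $d_\sigma$ and character $\chi_\sigma$. It defines the idempotent
$$e_\sigma=d_\sigma\overline{\chi_\sigma}\cdot m_H ,$$
where $m_H$ is the Haar probability measure of $H$. The group $G$ acts on pairs by conjugation.

### Previous results

**Idempotent measures.** Cohen [Co] proved that on an abelian group every idempotent measure is a finite signed sum of measures $e_\sigma$. Green and Sanders [GS] bounded the number of terms by a function of the norm. The dual problem, for idempotents of the Fourier–Stieltjes algebra, is solved for non-abelian groups [Ho, Sa]. See [BGHJN] for recent bounds and an extension to Schur multipliers. These results do not describe convolution idempotents on non-abelian groups.

Rider [Ri] described the central idempotent measures on connected compact groups, and on certain product groups, in terms of normal subgroups. He showed that this description fails for disconnected groups in general. He also proved that a central idempotent of norm greater than $1$ on a compact group has norm bounded away from $1$. Central idempotents are known to have compact support on SIN groups [MM] and on connected groups [GMR].

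**Compact groups.** Azimifard, Samei and Spronk [ASS, Conjecture 0.1] conjectured that the centre $\mathrm{ZL}^1(G)$ of $L^1(G)$ is amenable exactly when $G$ has an open abelian subgroup. They proved necessity for connected groups and for products of finite groups. Alaghmandan and Crann [AC] proved sufficiency.

Alaghmandan and Spronk [AS] made the same conjecture for the algebra $\mathrm{ZA}(G)$ of class functions in the Fourier algebra, and proved sufficiency. Both converses are recorded as open in [Vu], which treats further examples.

**Discrete groups.** Let $\mathrm{FC}(G)$ be the subgroup of elements with finite conjugacy class. The algebra $\mathrm Z\ell^1(G)$ is amenable if $[G,\mathrm{FC}(G)]$ is finite ([St], [ASS, Theorem 2.2]). Alaghmandan, Choi and Samei [ACS] asked whether amenability forces the derived subgroup $G'$ to be finite when $G=\mathrm{FC}(G)$. They proved this for restricted direct products of finite groups. Alaghmandan [Al] proved non-amenability for infinite FC groups whose class sizes tend to infinity.

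### New results

**Theorem A.** *For every $M$ there is $L$ with the following property. Let $G$ be a locally compact group. Let $\mu\in\mathrm M(G)$ be central, with $\hat\mu$ integer-valued and $\|\mu\|\le M$. Then*
$$\mu=\sum_{j=1}^{\ell}\pm\, e_{\sigma_j},\qquad \ell\le L,$$
*where each pair $(H_j,\sigma_j)$ has $d_{\sigma_j}\le L$ and has at most $L$ conjugates in $G$.*

To my knowledge, the existence of such a decomposition is new even for profinite groups, and the uniform bound is new even for finite groups. The proof gives no explicit value for $L$.

One cannot require the $H_j$ to be normal. For example, take the sum of the Haar measures of the diagonal and antidiagonal circles in $O(2)\times O(2)$.

**Theorem B.** *For a compact group $G$ the following are equivalent:*

1. *$\mathrm{ZL}^1(G)$ is amenable;*
2. *$\mathrm{ZA}(G)$ is amenable;*
3. *$G$ has an open abelian subgroup.*

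**Theorem C.** *For a discrete group $G$, the algebra $\mathrm Z\ell^1(G)$ is amenable if and only if $[K,\mathrm{FC}(G)]$ is finite for some subgroup $K$ of finite index. In particular, for an FC group it is amenable if and only if $G'$ is finite.*

The proof of Theorem A has three parts. In §2 we show that $|\mu|$ has a spectral gap and also a Liouville property, and that together these force compactness. In §3 we cut $\mu$ into finitely many pieces using positive semicharacters of an ultraproduct. This device descends from the abelian theory [IA, Ta], but here the semicharacters come from the centre of a finite von Neumann algebra. In §4 we make the coefficients integers. Theorems B and C are proved in §§5–6.

### Conventions

Juxtaposition of measures is convolution, $f\cdot\mu$ is multiplication by a function, and ${}^g\mu=\delta_g\mu\delta_{g^{-1}}$. For measures, "invariant" refers to conjugation. Products of Radon measures are Radon products. We write $H(\mu)$ for the closed subgroup generated by $\operatorname{supp}\mu$. If $b$ is $K$-invariant and $a$ is supported on a coset $xK$, then
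$$ab=({}^xb)\,a. \tag{1}$$

The stabilizer of a pair is closed, so it is open if the pair has finitely many conjugates.

We use Clifford's theorem for compact groups: the restriction of an irreducible representation to a closed normal subgroup is a multiple of the sum over one orbit. In particular these orbits are finite. If the subgroup has index at most $n$, the restriction has at most $n$ irreducible summands.

Call an element of a Banach algebra *integral* if it is annihilated by $P_m(t)=\prod_{|k|\le m}(t-k)$ for some $m$. Equivalently, it is an integer combination of orthogonal idempotents. Homomorphic images of integral elements are integral, and so are differences of commuting integral elements. **A nonzero integral element has norm at least $1$.** Irreducible representations separate measures, so a central measure $\mu$ is integral exactly when $\hat\mu$ is integer-valued.

## 2. Spectral gap and compactness

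**Lemma 2.1.** *Let $\mu\ne0$ be a central integral measure on $H=H(\mu)$. Let $U$ be a unitary representation of $H$, let $v$ be a vector, and let $v_0$ be its projection onto the invariant vectors. Then*
$$\|v-v_0\|^2\le\|\mu\|\int\|U(x)v-v\|^2\,d|\mu|(x).$$

*Proof.* The measure $\kappa=2\|\mu\|\delta_1-|\mu|-|\mu|^*$ is central, and the integral equals $\langle U(\kappa)v,v\rangle$.

Suppose $\sigma$ is irreducible and $\hat\kappa(\sigma)<1/\|\mu\|$. For every irreducible $\pi$ and every unit vector $w$,
$$\big\|\big((\sigma\otimes\pi)(\mu)-\hat\mu(\pi)\big)w\big\|\le\int\|(\sigma(x)\otimes1)w-w\|\,d|\mu|\le\big(\|\mu\|\,\hat\kappa(\sigma)\big)^{1/2}<1 .$$
The operator on the left is integral, so it is zero. Hence $\pi(f\cdot\mu)=0$ for every $\pi$ and every matrix coefficient $f$ of $\sigma-1$. Thus $\sigma=1$ on $\operatorname{supp}\mu$, and $\sigma$ is trivial.

It follows that $\kappa^2-\kappa/\|\mu\|$ is positive in every irreducible representation, hence in $U$. So the positive operator $U(\kappa)$ has no spectrum in $(0,1/\|\mu\|)$. Its kernel is the space of invariant vectors. ∎

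The next lemma is a symmetrization argument of Hewitt–Savage type.

**Lemma 2.2.** *Let $\nu$ be a central probability measure and $F$ a continuous function with $|F|\le1$. Put*
$$g_k(x)=\int F(xy)\,d\nu^k(y)-\int F\,d\nu^{k+1}.$$
*Then $\int|g_k|^2\,d\nu\le1/(k+1)$.*

*Proof.* Let $X_0,\dots,X_k$ be independent with law $\nu$, and put
$$Y_j=(X_0\cdots X_{j-1})X_j(X_0\cdots X_{j-1})^{-1}.$$
Conditionally on $(X_l)_{l\ne j}$, the variable $Y_j$ has law $\nu$. Since $\int g_k\,d\nu=0$, the variables $g_k(Y_j)$ are orthogonal, each with squared norm $\int|g_k|^2d\nu$. Moreover
$$X_0\cdots X_k=Y_j\,X_0\cdots X_{j-1}X_{j+1}\cdots X_k .$$
So the inner product of $F(X_0\cdots X_k)$ with each $g_k(Y_j)$ is $\int|g_k|^2d\nu$. Apply Bessel's inequality. ∎

**Proposition 2.3.** *If $\mu\neq0$ is central and integral, then $H(\mu)$ is compact.*

*Proof.* Work on $H=H(\mu)$ with $\nu=|\mu|/\|\mu\|$. Let $F$ be a bounded function such that $x\mapsto F(x\,\cdot)$ is continuous in the supremum norm. The functions $g_k$ are then equicontinuous, so by Lemma 2.2 they tend to $0$ at every point of $\operatorname{supp}\nu$.

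A cluster point of the Cesàro averages of $(\nu^k)$ is therefore a mean on these functions that is invariant under left translation by $\operatorname{supp}\nu$, and hence by $H$. Thus $H$ is amenable, and its regular representation has almost invariant vectors. By Lemma 2.1 it has a nonzero invariant vector, so $H$ is compact. ∎

For a compact group $H$ and a finite nonempty set $\Sigma\subset\widehat H$, put
$$D(\Sigma)=\sum_{\sigma\in\Sigma}d_\sigma^2,\qquad \operatorname{dist}_\Sigma(x,y)^2=\frac1{D(\Sigma)}\sum_{\sigma\in\Sigma}d_\sigma\|\sigma(x)-\sigma(y)\|_{\rm HS}^2 .$$
This pseudometric is bi-invariant. Say that $(\mu,\Sigma)$ is *$(\varepsilon,s)$-tight* if $s$ Borel sets of diameter at most $\varepsilon$ cover $H$ up to a set of $|\mu|$-measure at most $\varepsilon$.

**Proposition 2.4.** *Let $\mu\ne0$ be central and integral on $H=H(\mu)$, with $\|\mu\|\le M$. Put $\varepsilon=10^{-4}M^{-2}$. Suppose that $(\mu,\Sigma)$ is $(\varepsilon,s)$-tight and $(\frac1{10k},s')$-tight, where $k=\lceil(s+1)/\varepsilon^3\rceil$. Then $D(\Sigma)\le2(s'+1)^k$.*

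*Proof.* Write $D=D(\Sigma)$. Give $\bigoplus_{\sigma\in\Sigma}M_{d_\sigma}(\mathbb C)$ the inner product defined by the trace $D^{-1}\sum d_\sigma\operatorname{Tr}_\sigma$. The group $H$ acts unitarily on this $D$-dimensional space by left multiplication. Write $x\cdot T$ for the induced conjugation action on operators.

Let $P_y$ be the projection onto the unit vector $(\sigma(y))_\sigma$. Then, with $\|\cdot\|_1$ the trace norm,
$$x\cdot P_y=P_{xy},\qquad\|P_x-P_y\|_1\le2\operatorname{dist}_\Sigma(x,y),\qquad\int P_y\,dm_H(y)=I/D .$$
The last identity is Schur orthogonality. Put $\nu=\frac12(\delta_1+|\mu|/\|\mu\|)$ and $C_l=\int P_y\,d\nu^l(y)$. Add the set $\{1\}$ to both covers.

Call a member $B$ of the first cover *heavy* if $\nu(B)\ge\varepsilon/(s+1)$. Let $x$ lie in a heavy set $B$. Choose a contraction $T$ with
$$\operatorname{Tr}T(x\cdot C_k-C_{k+1})=\|x\cdot C_k-C_{k+1}\|_1.$$
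Lemma 2.2, applied to $F(y)=\operatorname{Tr}(TP_y)$, gives $x'\in B$ with $|\operatorname{Tr}T(x'\cdot C_k-C_{k+1})|\le\varepsilon$. Since $\|x\cdot C_k-x'\cdot C_k\|_1\le 2\varepsilon$, we get $\|x\cdot C_k-C_{k+1}\|_1\le3\varepsilon$.

The set $\{1\}$ is heavy, and the heavy sets cover all but $2\varepsilon$ of $\nu$. Writing $C=C_k$, we obtain
$$\int\|x\cdot C-C\|_1\,d\nu(x)\le10\varepsilon .$$

The Powers–Størmer inequality [PS] gives $\|x\cdot C^{1/2}-C^{1/2}\|_{\rm HS}^2\le\|x\cdot C-C\|_1$. Let $Q$ be the projection of $C^{1/2}$ onto the invariant operators. Since $|\mu|\le2M\nu$, Lemma 2.1 gives
$$\|C^{1/2}-Q\|_{\rm HS}^2\le20M^2\varepsilon<1/400.$$
So $\|C-Q^2\|_1\le1/10$. Averaging over $H$ gives $\|I/D-Q^2\|_1\le1/10$. Thus $\|C-I/D\|_1\le1/5$.

Now choose a point in each member of the second cover. With probability at least $9/10$, a product of $k$ independent $\nu$-distributed elements is within $1/10$ of a product of $k$ chosen points. Hence there is a projection $W$ of rank at most $(s'+1)^k$ with $\operatorname{Tr}(WC)\ge\frac9{10}\cdot\frac{99}{100}$. It follows that $\operatorname{rank}(W)/D\ge1/2$. ∎

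## 3. The decomposition

This section proves Theorem A with arbitrary coefficients.

**Proposition 3.1.** *For every $M$ there is $L_0$ such that every central integral measure of norm at most $M$ is a linear combination of at most $L_0$ idempotents $e_\sigma$, whose pairs have degree at most $L_0$ and at most $L_0$ conjugates.*

Suppose not. For each $i\in\mathbb N$ choose a counterexample $\mu_i\in\mathrm M(G_i)$ to the value $L_0=i$. The group $S_i=H(\mu_i)$ is compact and normal in $G_i$. Fix a nonprincipal ultrafilter $\omega$. All limits in $i$, and the phrase "most $i$", refer to $\omega$.

### 3.1. The limit algebra

Put $\nu_i=\frac12(\delta_1+|\mu_i|/\|\mu_i\|)$. Let $\lambda_i$ be the central probability measure proportional to $\sum_{k\ge1}k^{-2}\nu_i^k$. Since $\sum_{0<j<k}j^{-2}(k-j)^{-2}=O(k^{-2})$, there is a constant $c$, independent of $i$, with
$$\delta_1\le c\lambda_i,\qquad|\mu_i|\le c\lambda_i,\qquad\lambda_i^2\le c\lambda_i .$$

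Let $S=\prod_\omega S_i$. Let $\lambda$ on $S$ and $\lambda^{(2)}$ on $S\times S$ be the Loeb measures of $(\lambda_i)$ and $(\lambda_i\times\lambda_i)$. We use the following standard facts [Lo, Kei].

* Every bounded measurable function agrees almost everywhere with a limit of uniformly bounded Borel functions, and integrals pass to the limit. Similarly, every measurable set agrees up to a null set with an ultraproduct of Borel sets.
* The measure $\lambda^{(2)}$ extends $\lambda\times\lambda$, and Fubini's theorem holds for $\lambda^{(2)}$-measurable functions.

Multiplication $S\times S\to S$ pushes $\lambda^{(2)}$ to a measure at most $c\lambda$. The map $\lim a_i\mapsto(a_i\cdot\lambda_i)$ therefore extends to an isometry of $L^1(\lambda)$ onto a closed unital subalgebra $A$ of the Banach algebra ultraproduct $\prod_\omega\mathrm M(S_i)$. We view elements of $A$ both as densities and as measures on $S$. The product is given by
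$$\int\varphi\,d(ab)=\int\varphi(xy)a(x)b(y)\,d\lambda^{(2)}(x,y). \tag{2}$$
The element $\mu=(\mu_i)$ lies in $A$. It is integral and commutes with all of $A$.

### 3.2. A finite lattice

A *semicharacter* is a measurable function $\rho:S\to[0,1]$ with $\rho(xy)=\rho(x)\rho(y)$ for $\lambda^{(2)}$-almost all $(x,y)$. By (2), the map $a\mapsto\rho\cdot a$ is then an algebra endomorphism of $A$. Products of semicharacters are semicharacters, and so is $1_{\{\rho=1\}}=\lim_k\rho^k$.

Let $\mathcal L$ be the family of sets $\{\rho=1\}$, taken modulo $|\mu|$-null sets. It contains $\varnothing$ and $S$, and it is closed under intersection.

**Lemma 3.2.** *Every semicharacter is $\{0,1\}$-valued $|\mu|$-almost everywhere. The family $\mathcal L$ is finite, and distinct members satisfy $|\mu|(E\triangle E')\ge1$.*

*Proof.* Let $E=\{\rho=1\}$. The measure $\rho^k\cdot\mu$ commutes with $\rho^k\cdot(1_E\cdot\mu)=1_E\cdot\mu$, and both are integral. Their difference tends to $0$ in norm, so it vanishes for large $k$. This proves the first claim.

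Suppose $E'\subsetneq E$ in $\mathcal L$. Then $1_E\cdot\mu$ commutes with $1_E\cdot(1_{E'}\cdot\mu)=1_{E'}\cdot\mu$. Their difference is nonzero and integral, so $|\mu|(E\setminus E')\ge1$. Taking intersections gives the separation claim.

Chains in $\mathcal L$ therefore have at most $M$ steps. Two distinct immediate successors of $E$ intersect in $E$, so $E$ has at most $M$ immediate successors. Hence $\mathcal L$ is finite. ∎

For $E\in\mathcal L$ put $E^\circ=E\setminus\bigcup_{E'\subsetneq E}E'$. Then $E$ is the disjoint union of the sets $(E')^\circ$ with $E'\subseteq E$. Intersecting $E$ with $\{\rho=1\}$ shows:
$$\text{on }E^\circ,\text{ each semicharacter is either }0\ \ |\mu|\text{-a.e. or }1\ \ |\mu|\text{-a.e.} \tag{3}$$

### 3.3. Lifting the pieces

Put $n=|\mathcal L|!$.

**Lemma 3.3.** *For most $i$ there are open subgroups $G_{E,i}\le G_i$ of index at most $n$, and measures $\eta_{E,i}$, for $E\in\mathcal L$, such that:*

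1. *$\mu_i=\sum_E\eta_{E,i}$, and $(\eta_{E,i})_i=1_{E^\circ}\cdot\mu$ in the ultraproduct;*
2. *$\eta_{E,i}$ is $G_{E,i}$-invariant and supported on $J_{E,i}=S_i\cap G_{E,i}$;*
3. *$n!\,\eta_{E,i}$ is integral.*

*Proof.* **An action on $\mathcal L$.** Represent each $E\in\mathcal L$ by Borel sets $E_i\subseteq S_i$, using $S_i$ itself for $E=S$. Conjugation by any element of $\prod_\omega G_i$ permutes the semicharacters. Hence
$$\sup_{g\in G_i}\ \max_{E}\ \min_{E'}\ |\mu_i|(gE_ig^{-1}\triangle E_i')\longrightarrow0 .$$
By the separation in Lemma 3.2, for most $i$ the minimizing $E'$ is unique, and $gE:=E'$ defines an action of $G_i$ on $\mathcal L$. Let $G_{E,i}$ be the stabilizers and $K_i$ the kernel. They have index at most $n$. They are open because conjugation acts continuously on $L^1(|\mu_i|)$.

We may arrange that $gE_ig^{-1}=(gE)_i$ modulo $|\mu_i|$-null sets. To do this, take one $E$ in each orbit and project $1_{E_i}$ onto the $G_{E,i}$-invariant vectors of $L^2(|\mu_i|)$. The projection lies in the closed convex hull of the orbit, so it is within $o(1)$ of $1_{E_i}$. Replace $E_i$ by the set where the projection exceeds $1/2$, and define the other sets by conjugation.

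**Each $E_i$ lies almost inside its stabilizer.** We claim that $|\mu_i|(E_i\setminus G_{E,i})\to0$. Otherwise there are $x_i\notin G_{E,i}$ such that the restrictions of $|\mu_i|$ to $E_i\cap x_iK_i$ define a nonzero $a\in A$. For most $i$, the set $x_iE$ is one fixed $E'\ne E$. By (1),
$$a\,(1_E\cdot|\mu|)=(1_{E'}\cdot|\mu|)\,a .$$
Apply the multiplicative functional $b\mapsto\int\rho\,db$, where $\rho$ is a semicharacter defining $E$. This gives $|\mu|(E)=|\mu|(E\cap E')$. Since $|\mu|(E')=|\mu|(E)$, we get $E'=E$, a contradiction.

**Integral lifts.** Let $b_i$ be the restriction of $\mu_i$ to $E_i\cap G_{E,i}$. It is $G_{E,i}$-invariant, and $(b_i)=1_E\cdot\mu$. Hence $\|P(b_i)\|\to0$, where $P=P_{\lfloor M\rfloor}$. For most $i$, the spectrum of $b_i$ in $\mathrm M(J_{E,i})$ therefore lies inside the circles $|z-k|=1/3$, $|k|\le M$.

The resolvents are uniformly bounded on these circles, because
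$$(z-b_i)^{-1}=Q_z(b_i)\,(P(z)-P(b_i))^{-1},\qquad Q_z(t)=\frac{P(z)-P(t)}{z-t}.$$
Apply the nearest-integer function to $b_i$ by holomorphic functional calculus, and call the result $\mu_i^E$. It is integral and supported on $J_{E,i}$. We have ${}^g\mu_i^E=\mu_i^{gE}$ and $\mu_i^S=\mu_i$. The resolvent bound lets the contour integrals pass to the ultraproduct, so $(\mu_i^E)=1_E\cdot\mu$.

If $E'\subseteq E$, then $\mu_i^{E'}$ has mass $o(1)$ outside $G_{E,i}$. When $\mu_i^{E'}\neq 0$, apply Lemma 2.1 to the permutation representation of $H(\mu_i^{E'})$ on $\ell^2(\mathcal L)$. The basis vector at $E$ is within $o(1)$ of an invariant vector, so for most $i$ it is invariant. Thus $\mu_i^{E'}$ is supported on $J_{E,i}$.

**The pieces.** Define $\eta_{E,i}$ by Möbius inversion from $\mu_i^E=\sum_{E'\subseteq E}\eta_{E',i}$. Statements 1 and 2 follow.

Let $\pi\in\widehat{J_{E,i}}$ and $E'\subseteq E$. The operator $\pi(\mu_i^{E'})$ is diagonalizable with integer eigenvalues, and its eigenspaces are invariant under $S_i\cap K_i$. By Clifford's theorem its normalized trace lies in $\frac1{n!}\mathbb Z$. The scalar $\hat\eta_{E,i}(\pi)$ is an integer combination of these traces. This proves 3. ∎

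### 3.4. The pieces have bounded Fourier support

Fix $E$ such that $\eta_i:=n!\,\eta_{E,i}$ is nonzero for most $i$. Put $J_i=J_{E,i}$ and $H_i=H(\eta_i)$. The group $H_i$ is normal in $G_{E,i}$. The element $\eta=(\eta_i)=n!\,1_{E^\circ}\cdot\mu$ has norm at least $1$.

**Lemma 3.4.** *The sum of $d_\sigma^2$ over $\{\sigma\in\widehat{H_i}:\hat\eta_i(\sigma)\ne0\}$ is bounded along $\omega$.*

*Proof.* Otherwise choose finite $J_i$-invariant subsets $\Sigma_i$ of these sets with $D(\Sigma_i)\to\infty$. We shall show that $(\eta_i,\Sigma_i)$ is tight, contradicting Proposition 2.4.

**Step 1: a representation of $S_i$.** For each $J_i$-orbit $O\subseteq\Sigma_i$, choose $\pi_O\in\widehat{J_i}$ lying over $O$. Put $\pi_i=\bigoplus_O\operatorname{Ind}_{J_i}^{S_i}\pi_O$.

Let $\mathcal M_i$ be the direct sum of the full matrix algebras of these summands. Give it the tracial state that assigns weight $D(O)/D(\Sigma_i)$ to the summand $O$. Let $q_i\in\mathcal M_i$ be the projection onto the canonical copy of $\bigoplus_O\pi_O$. It commutes with $\pi_i(J_i)$, and Clifford's theorem gives
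$$\|q_i\pi_i(x)-q_i\pi_i(y)\|_2^2=\frac{\operatorname{dist}_{\Sigma_i}(x,y)^2}{[S_i:J_i]}\qquad(x,y\in H_i). \tag{4}$$
Each $\pi_O(\eta_i)$ is a nonzero integer. So $q_i=w_i\pi_i(\eta_i)$ for some $w_i\in\mathcal M_i$ with $\|w_i\|\le1$.

Let $(\mathcal M,\tau)$ be the tracial ultraproduct of the $\mathcal M_i$. We obtain a homomorphism $\pi$ from $S$ to its unitary group, a homomorphism $\pi:A\to\mathcal M$, and elements $q,w\in\mathcal M$ with $q=w\pi(\eta)$. For $m\in\mathcal M$ and $a\in A$,
$$\tau(m\pi(a))=\int\tau(m\pi(x))\,da(x). \tag{5}$$

**Step 2: the separable part of $\pi$.** Let $\mathcal N$ be the von Neumann algebra generated by $\pi(A)$. For any finite orthonormal family $(m_l)$ in $L^2(\mathcal M)$,
$$\sum_l\int|\langle\pi(x),m_l\rangle|^2\,d\lambda(x)\le1.$$
So $a\mapsto\pi(a)$ is a Hilbert–Schmidt operator from $L^2(\lambda)$ to $L^2(\mathcal M)$. It follows that $L^2(\mathcal N)$ is separable.

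Let $\mathbb E:\mathcal M\to\mathcal N$ be the trace-preserving conditional expectation, and put
$$\Phi(x)=\mathbb E(\pi(x)).$$
This is a measurable map from $S$ to the unit ball of $\mathcal N$ with the metric $\|\cdot\|_2$. Applying (5) to $m-\mathbb E(m)$ shows that, for each $m\in\mathcal M$,
$$\tau(m\pi(y))=\tau(m\Phi(y))\quad\text{for almost all }y .$$
Hence, for every $x\in S$, every $v\in\mathcal N$ and almost all $y$,
$$\tau(v\Phi(xy))=\tau(v\pi(x)\pi(y))=\tau(v\pi(x)\Phi(y))=\tau(v\Phi(x)\Phi(y)).$$
By separability and Fubini's theorem,
$$\Phi(xy)=\Phi(x)\Phi(y)\qquad\lambda^{(2)}\text{-almost everywhere}. \tag{6}$$

**Step 3: semicharacters.** The algebra $A$ is invariant under conjugation by $S$. So $\alpha_x=\operatorname{Ad}\pi(x)$ preserves $\mathcal N$. Applying $\mathbb E$ to $\pi(x)v=\alpha_x(v)\pi(x)$ gives
$$\Phi(x)v=\alpha_x(v)\Phi(x)\qquad(v\in\mathcal N).$$
This identity and its adjoint show that $R(x)=\Phi(x)^*\Phi(x)$ lies in the centre of $\mathcal N$. By (6), $R(xy)=R(x)R(y)$ almost everywhere.

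Identify the centre with $L^\infty(T)$ for a probability space $T$, and choose a jointly measurable version $\rho_t(x)=R(x)(t)\in[0,1]$. For almost every $t$, the function $\rho_t$ is a semicharacter. By (3), there is therefore one central projection $z\in\mathcal N$ with $R(x)=z$ for $|\eta|$-almost all $x$.

For such $x$ we have $\mathbb E(\pi(x)z)=\Phi(x)z=\Phi(x)$ and $\|\pi(x)z\|_2=\|z\|_2=\|\Phi(x)\|_2$. Therefore $\pi(x)z=\Phi(x)$. Also
$$\pi(\eta)=\int\Phi\,d\eta=\pi(\eta)z,$$
so $q=w\pi(\eta)$ satisfies $q=qz=zq$. Since $\eta$ is carried by $\prod_\omega J_i$, we conclude that
$$q\pi(x)=\pi(x)zq=\Phi(x)q\in\mathcal Nq\qquad\text{for }|\eta|\text{-almost all }x .$$

**Step 4: tightness.** The set $\mathcal Nq$ is separable for $\|\cdot\|_2$. Given $\varepsilon>0$, there are therefore finitely many balls of radius $\varepsilon/(3\sqrt n)$, say $s(\varepsilon)$ of them, that contain $q\pi(x)$ for all $x$ outside a set of $|\eta|$-measure $\varepsilon/2$.

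Lift their centres to $\mathcal M_i$ and enlarge the radius to $\varepsilon/(2\sqrt n)$. By (4), $(\eta_i,\Sigma_i)$ is $(\varepsilon,s(\varepsilon))$-tight for most $i$. The norms $\|\eta_i\|$ are bounded along $\omega$, and Proposition 2.4 uses only two values of $\varepsilon$. So $D(\Sigma_i)$ is bounded along $\omega$, a contradiction. ∎

*Proof of Proposition 3.1.* By Lemma 3.4, for most $i$ each nonzero $\eta_{E,i}$ is a linear combination of boundedly many idempotents $e_\sigma$ of bounded degree on $H(\eta_{E,i})$. The group $G_{E,i}$ permutes these pairs, so they have boundedly many conjugates in $G_i$. Summing over $E$ contradicts the choice of $\mu_i$. ∎

## 4. Integer coefficients

In this section "bounded" means bounded in terms of $M$. We use Dietzmann's lemma [Ro, §14.5]: a conjugation-invariant set of $s$ elements, each of order at most $r$, generates a finite group of order bounded in terms of $s$ and $r$.

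For a measure $a$ on a compact group $H$, define its *rank* by
$$\operatorname{rk}_Ha=\dim\operatorname{span}\{\delta_ha:h\in H\}.$$
If $a$ is central on $H$, this equals $\sum_{\hat a(\sigma)\ne0}d_\sigma^2$. If a compact group $N$ normalizes $H$ and fixes $a$, and $f$ is supported on $N$, then
$$\operatorname{rk}_{HN}(af)\le\operatorname{rk}_H(a)\operatorname{rk}_N(f), \tag{7}$$
because $\delta_h\delta_xaf=(\delta_ha)(\delta_xf)$ for $h\in H$ and $x\in N$.

*Proof of Theorem A.* Write $\mu=\sum_{j\in J}c_je_{\sigma_j}$ as in Proposition 3.1. After averaging over conjugates, we may assume that the pairs are distinct and permuted by $G$, and that $c_j$ is constant on orbits. Let $K$ be the kernel of the action on $J$. It is open and normal, of bounded index.

If $a$ is $K$-invariant, so is its restriction $a_x$ to a coset $xK$. For $K$-invariant $f$ supported on $K$, (1) gives
$$fa_x=a_xf=({}^xf)a_x. \tag{8}$$

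**Localization.** Put $N_j=H_j\cap K$. Let $f_j$ be the sum of $e_\theta$ over the distinct constituents $\theta$ of $\sigma_j|_{N_j}$. These are commuting $K$-invariant idempotents, with $f_je_{\sigma_j}=e_{\sigma_j}$ and ${}^gf_j=f_{gj}$. For $T\subseteq J$ put
$$N_T=\prod_{j\in T}N_j,\qquad f_T=\prod_{j\in T}f_j,\qquad b_T=f_T\prod_{j\notin T}(\delta_1-f_j).$$
By (7), $f_T$ has bounded rank on $N_T$. The $b_T$ are orthogonal idempotents with sum $\delta_1$, so it suffices to decompose each $\mu b_T$.

Fix $T$, with stabilizer $G_T$. We have $\mu b_T=yb_T$, where $y=f_T\sum_{j\in T}c_je_{\sigma_j}$. If $x\notin G_T$, then ${}^xb_T$ is orthogonal to $b_T$, and (8) gives $y_xb_T=0$. So we may replace $y$ by its restriction to $G_T$. It is then central on $G_T$, and still satisfies $y=f_Ty$.

The measure $y$ is supported on the union of the groups $(H_j\cap G_T)N_T$, $j\in T$. Modulo $N_T$ these groups have bounded order, and $G_T$ permutes them. By Dietzmann's lemma they generate, together with $N_T$, a compact normal subgroup $H$ of $G_T$ with $[H:N_T]$ bounded. Thus $f_T$ has bounded rank on $H$.

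Write $y=\sum_t t\,p_t$, where $t$ runs over the boundedly many nonzero values of $\hat y$ on $\widehat H$, and $p_t=\sum_{\hat y(\sigma)=t}e_\sigma$. We have $\mu b_Tp_t=t\,b_Tp_t$. So whenever $b_Tp_t\ne0$, the number $t$ is an integer with $|t|\le M$. After expanding $b_T$, it remains to decompose $pf_U$, where $p=p_t$ and $U\subseteq J$.

**Making the terms central.** Put $N=H\cap K$. Write $f_T$ as a sum of boundedly many idempotents $u=\sum_{\theta\in\Theta}e_\theta$, where $\Theta$ is a $K$-orbit in $\widehat N$. Since $p=pf_T$, it suffices to treat $af_U$, where $a=pu$.

Suppose $a_x\ne0$. We may take $x\in H$. The measure $a_xa_x^*$ is nonzero, $K$-invariant, supported on $N$, and unchanged by convolution with $u$. It is therefore a nonzero multiple of $u$. By (8), $({}^xf)u=fu$ for every $K$-invariant $f$ on $K$.

Taking $f=u$ gives ${}^xu=u$, because ${}^xu$ is also an orbit sum. Taking $f=f_U$ then gives ${}^x(uf_U)=uf_U$. Since $p$ is $G_T$-invariant, $x$ fixes $af_U$.

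Let $G_a$ be the group generated by $K$ and all these $x$. Then $af_U$ is a central idempotent on $G_a$. It is supported on the compact group $(H\cap G_a)N_U$, which $K$ normalizes, and by (7) it has bounded rank there. So it is a sum of boundedly many $e_\sigma$ of bounded degree. The group $K$ permutes these pairs, so they have boundedly many conjugates in $G$. ∎

For compact groups we obtain the exact analogue of Cohen's coset ring.

**Corollary 4.1.** *Let $G$ be compact. A subset of $\widehat G$ is the support of $\hat\mu$ for a central idempotent $\mu$ if and only if it lies in the Boolean algebra generated by the sets*
$$\{\pi:\ \sigma\text{ has multiplicity }t\,d_\pi\text{ in }\pi|_H\},$$
*where $t\in\mathbb Q$ and $(H,\sigma)$ has finitely many conjugates.*

*Proof.* The function $\pi\mapsto\operatorname{Tr}\pi(e_\sigma)/d_\pi$ takes finitely many values, all rational, by Clifford's theorem. The displayed sets are its level sets, so Theorem A gives necessity. This function is also the transform of the average of the conjugates of $e_\sigma$. Polynomials in that average give the indicators of the level sets, which proves sufficiency. ∎

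## 5. Compact groups

A Banach algebra $\mathcal A$ is amenable if and only if it has a bounded approximate diagonal $(m_\alpha)$ in $\mathcal A\widehat\otimes\mathcal A$. For nonzero multiplicative functionals $\varphi,\psi$ on $\mathcal A$, the definition gives
$$(\varphi\otimes\psi)(m_\alpha)\longrightarrow\begin{cases}1,&\varphi=\psi,\\0,&\varphi\ne\psi.\end{cases} \tag{9}$$
We also use Moore's theorem [Mo]: a compact group whose irreducible representations have bounded degree has an open abelian subgroup.

**Proposition 5.1.** *Let $Q$ be a compact group and $\Delta$ a central idempotent measure on $Q\times Q$. Suppose that, for each $\pi\in\widehat Q$, the set $\{\pi':\hat\Delta(\pi,\pi')=1\}$ is finite and contains $\pi$. Then $Q$ has an open abelian subgroup.*

*Proof.* Write $\Delta=\sum_j\pm e_{\sigma_j}$ by Theorem A. Choose an open normal subgroup $K\le Q$ such that $K\times K$ fixes every pair $(H_j,\sigma_j)$. Let $a_j$ be the restriction of $\pm e_{\sigma_j}$ to $K\times K$, and put $u=\sum_j\hat a_j$ on $\widehat K\times\widehat K$.

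Write the normalized character of $\operatorname{Ind}_K^Q\theta$ as $\sum_\pi p_\theta(\pi)\chi_\pi/d_\pi$, a finite convex combination. This function vanishes off $K$, and on $K$ it is the average of the conjugates of $\chi_\theta/d_\theta$. Hence
$$u(\theta,\theta')=\sum_{\pi,\pi'}p_\theta(\pi)p_{\theta'}(\pi')\hat\Delta(\pi,\pi').$$
Consequently,
$$u(\theta,\theta)>0\quad\text{and}\quad u(\theta,\cdot)\text{ has finite support}. \tag{10}$$

Let $P_j$ be the second projection of $H_j\cap(K\times K)$, and put $N_j=\{y\in K:(1,y)\in H_j\}$. Both are closed and normal in $K$. Since $\{1\}\times K$ normalizes $H_j$, we have $[K,P_j]\subseteq N_j$. We use three facts.

* **(a)** The value $\hat a_j(\theta,\theta')$ depends on $\theta'$ only through its normalized character on $P_j$.
* **(b)** This value is zero unless $\theta'|_{N_j}$ contains one of the finitely many constituents of $\sigma_j|_{\{1\}\times N_j}$.
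* **(c)** If irreducible representations $\theta_1,\theta_2$ of a compact group share a constituent on a closed normal subgroup, then $\theta_1\subseteq\theta_2\otimes\psi$ for an irreducible representation $\psi$ of the quotient. Indeed, $\theta_1\otimes\bar\theta_2$ has nonzero vectors fixed by the subgroup.

Suppose $K$ has unbounded degrees. Choose a maximal set $T$ of indices, possibly empty, such that $\bar K=K/\prod_{j\in T}N_j$ has unbounded degrees.

For $j\notin T$, the quotient of $\bar K$ by the image of $N_j$ has bounded degrees. By (b) and (c) there is $d_0$ such that $\hat a_j(\theta,\theta')=0$ whenever $j\notin T$ and $\theta'$ is an irreducible representation of $\bar K$ of degree greater than $d_0$.

For $j\in T$, the image of $P_j$ lies in the centre $Z$ of $\bar K$. By (a), for these $\theta'$ the value $u(\theta,\theta')$ depends on $\theta'$ only through its central character.

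We claim that infinitely many irreducible representations of $\bar K$ of degree greater than $d_0$ share a central character. If $\bar K/Z$ has unbounded degrees, take the trivial central character. Otherwise let $b$ bound the degrees of $\bar K/Z$, and take the central character $\zeta$ of a representation of degree greater than $bd_0$. By (c), every irreducible representation over $\zeta$ has degree greater than $d_0$. There are infinitely many of them: $\bar K/Z$ is infinite, so $\operatorname{Ind}_Z^{\bar K}\zeta$ is infinite-dimensional, and its multiplicities are finite.

For $\theta,\theta'$ in this infinite family, $u(\theta,\theta')=u(\theta,\theta)$. This contradicts (10). So $K$ has bounded degrees, and Moore's theorem applies. ∎

The next lemma is independent of Theorem A. Its use of the coset ring follows Forrest and Runde [FR].

**Lemma 5.2.** *Let a compact group $B$ act continuously by automorphisms on a compact group $X$, with orbit relation $\mathcal R\subseteq X\times X$. Suppose $1_{\mathcal R}$ is a pointwise limit of a bounded net in the Fourier algebra $\mathrm A(X\times X)$. Then some open subgroup of $B$ fixes an open subgroup of $X$ pointwise.*

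*Proof.* The function $1_{\mathcal R}$ lies in the Fourier–Stieltjes algebra of the discrete group $X\times X$. By Host's theorem [Ho], $\mathcal R$ is a Boolean combination of cosets. Splitting along subgroups of finite index, write it as a finite union of sets $C\setminus(C_1\cup\dots\cup C_r)$, where $C$ is a coset and the $C_l\subset C$ are cosets of infinite index.

Such a set is dense in $C$. Indeed, by precompactness, finitely many translates of any nonempty relatively open subset of $C$ cover $C$. By B. H. Neumann's lemma, finitely many cosets of infinite index cannot cover $C$. Since $\mathcal R$ is closed, it is therefore a union of finitely many closed cosets, say $n$ of them.

The orbit of $1$ is $\{1\}$. So if the first projection of one of these cosets contains $1$, that coset is a subgroup meeting $\{1\}\times X$ trivially. It then has at most one point above each $x\in X$. The first projections of the remaining cosets miss an open neighbourhood $U$ of $1$. Hence every point of $U$ has an orbit of size at most $n$.

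Choose $x_0\in U$ with largest orbit. Its stabilizer $B_0$ is open. Since $B\setminus B_0$ is compact, all points near $x_0$ have stabilizer contained in $B_0$, and therefore equal to $B_0$ by maximality. The subgroup of $X$ fixed by $B_0$ thus has interior, so it is open. ∎

*Proof of Theorem B.* The implications $3\Rightarrow1$ and $3\Rightarrow2$ are proved in [AC] and [AS].

If $\mathrm{ZL}^1(G)$ is amenable, take a weak\* cluster point $\Delta\in\mathrm M(G\times G)$ of a bounded approximate diagonal, as in [ASS]. By (9), $\hat\Delta(\pi,\pi')=\delta_{\pi,\pi'}$. Proposition 5.1 gives 3.

If $\mathrm{ZA}(G)$ is amenable, apply (9) to point evaluations. A bounded approximate diagonal is bounded in $\mathrm A(G\times G)$ and converges pointwise to the indicator of the conjugacy relation. By Lemma 5.2, two open subgroups of $G$ centralize each other. Their intersection is open and abelian. ∎

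## 6. Discrete groups

Let $F$ be a normal subgroup of a discrete group $G$ with $F\subseteq\mathrm{FC}(G)$. Write $\ell^1(F)^G$ for the commutative algebra of $G$-invariant elements of $\ell^1(F)$. For $F=\mathrm{FC}(G)$ this is $\mathrm Z\ell^1(G)$. We use these standard facts [Ro, §§10.1, 14.5].

* The group $F'$ is torsion. Every finite set of torsion elements of $F$ lies in a finite subgroup of $F$ that is normal in $G$.
* An FC group with an abelian subgroup of finite index has centre of finite index. By Schur's theorem its derived subgroup is then finite.

Suppose $[K,F]$ is finite for some $K$ of finite index. We may take $K$ normal. The second fact, applied to $F/[K,F]$, shows that $F'$ is finite. So the last sentence of Theorem C follows from the first.

### Sufficiency in Theorem C

Let $F=\mathrm{FC}(G)$ and let $K$ be as above. Since $F'$ is finite, we may replace $K$ by $KF$. Then $\mathrm{FC}(K)=F$, and $\ell^1(F)^K$ is amenable by [ASS, Theorem 2.2].

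Amenability passes to the fixed algebra of the finite group $G/K$ (compare [Kep]). Explicitly, if $(m_\alpha)$ is a bounded approximate diagonal for $\ell^1(F)^K$, then
$$1-\prod_{g,h\in G/K}\big(1-(g\otimes h)m_\alpha\big)$$
is one for $\ell^1(F)^G$.

### Necessity in Theorem C

We show, for any $F$ as above, that amenability of $\mathcal A=\ell^1(F)^G$ forces $[K,F]$ to be finite for some $K$ of finite index.

If $N\subseteq F$ is normal in $G$, then $\ell^1(F/N)^G$ is a quotient of $\mathcal A$, so it is amenable. In particular we may factor out finite normal subgroups of $G$ contained in $F$.

At each stage, $(m_\alpha)\subset\ell^1(F\times F)$ denotes an approximate diagonal for $\mathcal A$ with $\|m_\alpha\|\le M$. We let $B$ be the closure of the image of $G$ in $\prod_C\operatorname{Sym}(C)$, where $C$ runs over the $G$-classes in $F$. This is a profinite group acting on $F$ by automorphisms.

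**Step 1: we may assume that $F'$ is central in $F$.**

Let $Q$ be the closure of the image of $F$ in $B$. It is normal in $B$ and contains $F/Z(F)$. The normalized character of each $\pi\in\widehat Q$ defines a multiplicative functional on $\mathcal A$. Two of these agree exactly when the $B$-averages of the normalized characters agree, that is, when the representations are $B$-conjugate.

The $B$-orbits in $\widehat Q$ are finite. By (9), a weak\* cluster point of the images of $m_\alpha$ in $\mathrm M(Q\times Q)$ satisfies the hypotheses of Proposition 5.1. So $F/Z(F)$ is a virtually abelian FC group, and its derived subgroup is finite.

Thus $F'\subseteq Z(F)Y$ for a finite set $Y\subseteq F'$. Factor out the normal closure of $Y$, which is finite.

**Step 2: we may also assume that $[K,F]=F'$ for a normal subgroup $K\supseteq F$ of finite index.**

Put $V=F/F'$. Two elements of $\widehat V$ agree on the amenable algebra $\ell^1(V)^G$ exactly when they lie in the same $B$-orbit. By (9), Lemma 5.2 applies to $X=\widehat V$.

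So a subgroup $K\supseteq F$ of finite index in $G$, which we may take normal, fixes an open subgroup of $\widehat V$ pointwise. The annihilator of that open subgroup is finite and contains $[K,V]$. Since $F'$ is torsion, the finitely many elements of $[K,V]$ lift to torsion elements of $F$. Factor out their normal closure.

**Step 3: the group $Z=F'=[K,F]$ is finite.**

We keep the notation $V=F/Z$, and put $n=[G:K]$. The group $K$ acts trivially on $V$, and $Z$ is central in $F$. So $K$ fixes every commutator of elements of $F$, and hence centralizes $Z$.

It follows that $(x,k)\mapsto[x,k]$ is a homomorphism in each variable from $F\times K$ to $Z$. The $K$-class of $x$ is therefore $xZ_x$, where $Z_x=[x,K]$ is a finite subgroup of $Z$.

For $\zeta\in\widehat Z$ define the subgroup
$$R_\zeta=\{x\in F:Z_x\subseteq\ker\zeta\}\supseteq Z.$$
Since $R_\zeta/\ker\zeta$ is abelian, $\zeta$ extends to a homomorphism $\chi_\zeta:R_\zeta\to\mathbb T$. Extend $\chi_\zeta$ by zero to $F$. For each $\xi\in\widehat V$, the function $\xi\chi_\zeta$ defines a multiplicative functional on $\ell^1(F)^K$. This is checked directly on the normalized class sums $\delta_xm_{Z_x}$.

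Two multiplicative functionals on $\ell^1(F)^K$ that agree on $\mathcal A$ have the same $G/K$-average. By linear independence they are $G/K$-conjugate. So the set of $\xi$ for which $\xi\chi_\zeta$ and $\chi_\zeta$ agree on $\mathcal A$ is a union of at most $n$ cosets of $(R_\zeta/Z)^\perp$, including the trivial coset.

Let $bV$ be the Bohr compactification of $V$, and let $X_\zeta$ be the closure of $R_\zeta/Z$ in it. By (9),
$$\lim_\alpha\sum_{x,y}m_\alpha(x,y)\chi_\zeta(x)\chi_\zeta(y)\,t(yZ)=\int_{X_\zeta}t\,g_\zeta\,dm_{X_\zeta} \tag{11}$$
for $t\in\widehat V$, where $g_\zeta$ is a sum of at most $n$ distinct characters of $X_\zeta$, one of them trivial. Thus $|g_\zeta|\le n$ and $\int g_\zeta\,dm_{X_\zeta}=1$. By uniform approximation, (11) holds for all $t\in C(bV)$.

Suppose now that $Z$ is infinite.

*Claim. For every finite $Y\subseteq F$ and every $s$, there is $\zeta$ with $Y\subseteq R_\zeta$ and $[F:R_\zeta]\ge s$.*

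Let $W_0$ be the finite group generated by the $Z_y$, $y\in Y$. For $l=1,\dots,s$, choose $x_l,y_l\in F$ commuting with all earlier $x_j,y_j$, such that $z_l=[x_l,y_l]\notin W_{l-1}$. Put $W_l=\langle W_{l-1},z_l\rangle$, which is again finite.

This choice is possible because the centralizer of the earlier elements has finite index in $F$. If all its commutators lay in $W_{l-1}$, then $F/W_{l-1}$ would be virtually abelian, and $F'$ would be finite.

Extend the trivial character of $W_0$ one step at a time so that $\zeta(z_l)\ne1$ for each $l$, and then extend it to $Z$. Then $Y\subseteq R_\zeta$. The $x_l$ are distinct modulo $R_\zeta$, since $[x_lx_j^{-1},y_l]=z_l$ for $j\ne l$. This proves the claim.

Fix an integer $r>2M$ and put $s=4nr$. Use the claim to choose $\zeta_1,\dots,\zeta_r$ successively so that each $R_{\zeta_k}$ has index at least $s$ and contains, for every $j<k$, $s$ elements that are distinct modulo $R_{\zeta_j}$.

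Since $X_{\zeta_j}\cap V=R_{\zeta_j}/Z$, we get $m_{X_{\zeta_k}}(X_{\zeta_j})\le1/s$ for $j<k$. Hence there are continuous functions $t_k:bV\to[0,1]$ that vanish on $\bigcup_{j<k}X_{\zeta_j}$ and satisfy
$$\int(1-t_k)\,dm_{X_{\zeta_k}}\le\frac1{2n}.$$
For $\zeta=\zeta_k$ and $t=t_k$, the limit in (11) has modulus at least $1/2$.

The $r$ functions $\chi_{\zeta_k}(x)\chi_{\zeta_k}(y)t_k(yZ)$ are bounded by $1$. They have disjoint supports, because the $k$-th vanishes unless $y\in R_{\zeta_k}\setminus\bigcup_{j<k}R_{\zeta_j}$. Therefore $r/2\le M$, a contradiction. So $[K,F]$ is finite, and Theorem C is proved. ∎
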